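\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\DD{\mathbb{D}}
\def\EE{\mathbb{E}}
\def\cD{\mathcal{D}}
\def\cC{\mathcal{C}}
\def\sX{\mathsf{X}}
\def\ee{\mathrm{e}}
\def\disc{\mathrm{disc}}
\def\pr{\mathrm{pr}}

\begin{document}

\title{Equidistribution in higher order Fourier analysis\\ on finite abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an arithmetic regularity lemma and a counting lemma that hold in every degree, uniformly over all finite abelian groups. The structured part, pulled back to a finite covering group, is a nilsequence whose values along every system of linear forms equidistribute in a nilmanifold. These nilmanifolds fit together into a polynomial functor. As a consequence we identify the limits of functions on finite abelian groups with measurable functions on inverse limits of such functors. We then show that the covering group cannot be avoided: for the norms $U^{k+1}$ with $k\geq 4$, the regularity lemma with equidistributed nilsequences on the group itself is false. Thus nilspaces that are not nilmanifolds are necessary in the regularity theorem, although they are not needed in the inverse theorem.
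\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{Sz} Szegedy proposed to base higher order Fourier analysis on polynomial maps from arbitrary finite abelian groups to nilmanifolds, and he proved a structure theorem of this kind for the Gowers norm $U^3$. His program has three parts: a structure theorem for every norm $U^{k+1}$, a uniform version in which the map is equidistributed, and a limit theory whose objects are functions on inverse limits of nilmanifolds.

The first part is now understood. After the inverse theorems for the integers \cite{GTZ} and for $\mathbb{F}_p^n$ \cite{TZ}, Candela and Szegedy \cite{CS} proved a regularity theorem on all finite abelian groups. Its structured part comes from a map into a {\bf nilspace}, and this map is equidistributed on cubes. Candela, Gonz\'alez-S\'anchez and Szegedy showed that the nilspaces in question are factors of nilmanifolds \cite{CGS1} and that they embed in nilmanifolds \cite{CGS2}. The latter result proves the inverse conjecture of Jamneshan and Tao \cite{JT}; see \cite{JST} for the earlier case of bounded exponent. An embedding destroys equidistribution, however, and equidistribution is what turns the count of a linear pattern into an integral. The present paper deals with the second and third parts of the program.

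There are two difficulties. One is the question, recalled in \cite{CGS1}, whether nilmanifolds are enough or some families of groups need more general nilspaces. The other is that cubes do not determine other patterns. Write $\ZZ_q=\ZZ/q\ZZ$ and consider the $\ZZ_2$-valued quadratics
$$Q_1=\sum_{i=1}^n x_iy_i\ \text{ on }\ZZ_2^{2n},\qquad Q_2=\sum_{i=1}^n\binom{x_i}{2}\ \text{ on }\ZZ_4^n.$$
They have the same limiting distribution on cubes. If we replace the vertex $x+t_1+t_2+t_3$ of the $3$-cube by $x+t_1+t_2+3t_3$, then the resulting pattern has density $1$ in $(-1)^{Q_1}$ and density $0$ in $(-1)^{Q_2}$. Counting lemmas for general patterns are known for intervals of integers, by Green and Tao \cite{GT} under the flag condition and by Altman \cite{Alt} in general, and for $\mathbb{F}_p^n$ with $p$ fixed \cite{BFHHL,HHL}. To treat all groups and all patterns we make the target of the map a functor.

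\begin{definition}[Functor] A {\bf functor} $X$ consists of sets $X(d)$, $d\geq 0$, and of a map $X(d)\to X(d')$, $x\mapsto Lx$, for every integer $d'\times d$ matrix $L$, such that $Ix=x$ and $M(Lx)=(ML)x$. A {\bf morphism} $X\to Y$ is a family of maps $X(d)\to Y(d)$ commuting with all matrices. We call $X$ {\bf pointed} if $X(0)$ is a single point; its image in $X(d)$ is then denoted by $0$. For $S\subseteq[d]$ let $p_S$ be the diagonal matrix that keeps the coordinates in $S$ and kills the others. We say that $X$ has {\bf degree at most $k$} if every $x\in X(d)$ is determined by the points $p_Sx$ with $|S|\leq k$.
\end{definition}

An abelian group $A$ is regarded as the functor $d\mapsto A^d$. Maps between topological spaces are continuous unless we say otherwise. Lie groups are second countable and need not be connected.

\begin{definition}[Nil-model] A {\bf nil-model} of degree at most $k$ is a functor $Y=N/\Gamma$, where $N$ is a pointed functor of degree at most $k$ consisting of Lie groups and homomorphisms, and $\Gamma$ is a subfunctor of discrete cocompact subgroups.
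\end{definition}

For example, $Y(d)$ can be the group of polynomials $\ZZ^d\to\TT=\RR/\ZZ$ of degree at most $k$ that vanish at $0$. The quadratics $Q_1$ and $Q_2$ equidistribute in two different subfunctors of this example.

By Proposition \ref{models} each $N(d)$ is $k$-step nilpotent, so $Y(d)$ is a nilmanifold with a Haar probability measure $\mu$. Moreover $Y(1)$ is a filtered nilmanifold of degree at most $k$, and a morphism $g:A\to Y$ gives a polynomial map $A\to Y(1)$ in the usual sense. Fix metrics bounded by $1$ for the weak convergence of probability measures on the spaces $Y(d)$. For finite $A$ put
$$\disc(g)=\sum_{d\geq1}2^{-d}\,\mathrm{dist}(\nu_d,\mu),$$
where $\nu_d$ is the distribution of $g(x)$ for a uniformly random $x\in A^d$. A {\bf cover} of $A$ is a surjective homomorphism onto $A$ from a finite abelian group. Let $\DD$ be the closed unit disc. All norms are normalized.

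\begin{theorem}[Uniform structure theorem]\label{main} Let $k\geq1$ and $\epsilon>0$. Let $\eta$ be an arbitrary positive function of pairs $(Y,F)$, where $Y$ is a nil-model of degree at most $k$ and $F:Y(1)\to\DD$ is continuous. Then there is a finite set $\mathcal{M}$ of such pairs with the following property. For every finite abelian group $A$ and every $f:A\to\DD$ there are $(Y,F)\in\mathcal{M}$, a cover $\tau:B\to A$, a morphism $g:B\to Y$ and a decomposition $f=f_s+f_e+f_r$ on $A$ such that
\begin{enumerate}
\item $f_s\circ\tau=F\circ g$,
\item $\|f_e\|_1\leq\epsilon$,
\item $\|f_r\|_{U^{k+1}}\leq\eta(Y,F)$,
\item $\disc(g)\leq\eta(Y,F)$.
\end{enumerate}
The same statement holds with $B=A$ if nil-models are replaced by the pointed towers of Definition \ref{deftower}.
\end{theorem}

For a system $L=(L_1,\dots,L_m)$ of integer linear forms in $d$ variables put
$$t(L,f)=\EE_{x\in A^d}\prod_{i=1}^mf(L_ix),\qquad t(L,F)=\int_{Y(d)}\prod_{i=1}^mF(L_iy)\,d\mu(y).$$
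We call $L$ {\bf nondegenerate on $A$} if $m\geq2$, every form is primitive (has coprime coefficients), and every pair of forms maps $A^d$ onto $A^2$. For instance, $m$-term progressions are nondegenerate when $|A|$ is coprime to $(m-1)!$. Pulling back to a cover does not change any density, so the cover costs nothing in counting problems.

\begin{corollary}[Counting lemma]\label{count} In Theorem \ref{main}, for every system $L$, the difference $|t(L,f_s)-t(L,F)|$ is bounded by a quantity that depends only on $L,Y,F$ and $\eta(Y,F)$ and tends to $0$ with $\eta(Y,F)$. If $L$ is nondegenerate on $A$ and $m\leq k+2$, then also $|t(L,f)-t(L,f_s)|\leq m(\epsilon+\eta(Y,F))$.
\end{corollary}

A {\bf limit object} is a Borel function $F:Y(1)\to\DD$, where $Y$ is the inverse limit of a sequence of nil-models, of arbitrary degrees, along measure preserving morphisms. The number $t(L,F)$ is defined by the same formula. Limit objects for linear patterns were previously constructed in complexity one \cite{Sz2} and for $\mathbb{F}_p^n$ \cite{HHH}.

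\begin{theorem}[Limit theorem]\label{limit} Every sequence of functions $f_n:A_n\to\DD$ on finite abelian groups has a subsequence and a limit object $F$ such that $t(L,f_n)\to t(L,F)$ along the subsequence, for every $L$ that is nondegenerate on all but finitely many $A_n$. Conversely, for every limit object $F$ there are functions $f_n:A_n\to\DD$ on finite abelian groups with $t(L,f_n)\to t(L,F)$ for every system $L$ of primitive forms.
\end{theorem}

One might expect that the cover in Theorem \ref{main} can be removed, as it was removed from the inverse theorem between \cite{CGS1} and \cite{CGS2}. This is false, even if we ask for equidistribution on cubes only.

\begin{theorem}[Nilspaces are necessary]\label{negative} For every prime $p$ there are $\epsilon>0$, finite abelian $p$-groups $A_n$ and functions $f_n:A_n\to[0,1]$ with the following property. Let $k\geq4$, let $N/\Gamma$ be a filtered nilmanifold of degree at most $k$, not necessarily connected, and let $F:N/\Gamma\to\DD$ be continuous. Then there is no subsequence along which
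$$f_n=F\circ g_n+e_n+r_n,\qquad \|e_n\|_1\leq\epsilon,\qquad\|r_n\|_{U^{k+1}}\to0,$$
with polynomial maps $g_n:A_n\to N/\Gamma$ under which the distribution of a random $5$-dimensional cube tends to the Haar measure on the $5$-dimensional Host--Kra cubes of $N/\Gamma$.
\end{theorem}

For each pair $(Y,F)$ we can therefore make $\eta(Y,F)$ so small that this pair serves only finitely many $f_n$ with $B=A_n$. Hence the first statement of Theorem \ref{main} fails without covers. In the same way, the nilspaces in the regularity theorem of \cite{CS} cannot all be taken to be nilmanifolds.

\begin{remark} All our results are qualitative. We do not decide whether covers are needed for $k\leq3$. In particular Theorem \ref{negative} does not conflict with the uniform version for $k=2$ stated in \cite{Sz}.
\end{remark}

We close the introduction with an outline of the proofs and of the ideas that they borrow.

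\medskip

\noindent{\bf Step 1.~(towers)} The regularity theorem of \cite{CS} gives a morphism from $A$ into a tower. This is an iterated principal bundle whose structure groups are polynomial functors in the sense of Eilenberg and Mac Lane \cite{EM}. The matrix $2I$ commutes with all matrices and expands the fibres of a pointed tower. Tate's telescoping argument for canonical heights then shows that morphisms into pointed towers are rigid.

\medskip

\noindent{\bf Step 2.~(shrinking the fibres)} If the morphism is not equidistributed, we shrink one structure group at the cost of new ones of lower degree. The sampling argument is that of Bogdanov and Viola \cite{BV}, and the passage from an approximate to an exact relation is modelled on \cite{GT2,KL}. The induction resembles the shift argument for polynomial functors in \cite{Dr,BDR}.

\medskip

\noindent{\bf Step 3.~(nilpotent groups)} A pointed tower has a functor of nilpotent translation groups, analogous to the groups in \cite{HK,Sz}. As for nilspaces \cite{ACS}, the obstruction to lifting a translation is a bundle of lower degree. By adjoining these bundles we cover the tower by a nil-model. This is a functorial counterpart of the main theorem of \cite{CGS1}, from which we also take the idea of enlarging the group $A$.

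\medskip

\noindent{\bf Step 4.~(the obstruction)} On $\ZZ_{p^2}\times\ZZ_{p^4}\times\dots\times\ZZ_{p^{2\ell}}$, the periodicity of a single Heisenberg nilsequence imposes one equation for each pair of consecutive factors. We use this long chain of equations to add up the terms of a quadratic form of unbounded rank. On a nilmanifold the second group of the filtration would shift that form by a nonzero constant, and the chain forbids this.

\section{Towers and nilpotent groups}

We fix $k\geq1$. We write $\iota_1,\iota_2$ for the inclusions of the two blocks of variables in $d+b$, and $\pr_1,\pr_2$ for the projections to them. The action of the matrix $qI$ is denoted by $[q]$.

\subsection{Polynomial functors}

A {\bf fibre functor} is a functor $Z$ of degree at most $k$ consisting of compact abelian Lie groups and homomorphisms. The commuting idempotents $p_T$ give a decomposition $Z(d)=\bigoplus_{S\subseteq[d]}Z_S$, in which $p_T$ is the projection to the summands with $S\subseteq T$. Having degree at most $j$ means that $Z_S=0$ for $|S|>j$.

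\begin{lemma}\label{poly} Let $Z$ be a fibre functor.
\begin{enumerate}
\item For $z\in Z(d)$ the map $L\mapsto Lz$ is a polynomial of degree at most $k$. If $z$ has finite order $r$, then $Lz$ depends only on $L$ modulo $k!\,r$.
\item Closed subfunctors of groups in $Z$ satisfy the descending chain condition.
\item If $Z$ is pointed and has degree at most $j\geq1$, then $Z(d+b)=\iota_1Z(d)\oplus D_bZ(d)\oplus\iota_2Z(b)$, where $D_bZ=\ker\pr_1\cap\ker\pr_2$ is a pointed fibre functor of degree at most $j-1$.
\item If $Z$ is pointed, then $\prod_{j=1}^k([q]-q^j)=0$ on $Z(d)$ for every integer $q$.
\end{enumerate}
\end{lemma}

\begin{proof} Stack matrices $L_0,\dots,L_{k+1}$ and apply the result to $z$. No set of size at most $k$ meets each of the last $k+1$ blocks. Hence the alternating sum over all ways of killing some of these blocks is zero. Adding up the blocks gives
\begin{equation}\label{alt}
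\sum_{S\subseteq[k+1]}(-1)^{|S|}\Bigl(L_0+\sum_{i\in S}L_i\Bigr)z=0.
\end{equation}
The periodicity follows from Newton's formula, because $r$ divides $\binom{k!r}{j}$ for $1\leq j\leq k$.

For $|S|\leq k$ the matrix $p_S$ factors through $k$ variables. So a subfunctor of groups is determined by its value in the compact Lie group $Z(k)$, which proves the second claim. The third holds because $D_bZ(d)$ is the sum of the $Z_S$ for which $S$ meets both blocks.

If $\phi:\ZZ\to Z(d)$ has degree at most $j$, then $\phi(qn)-q^j\phi(n)$ has degree at most $j-1$. Starting from $\phi(n)=[n]z$ we find that $[n]\prod_{j=1}^k([q]-q^j)z$ does not depend on $n$. Now compare $n=0$ and $n=1$.
\end{proof}

In particular, for pointed $Z$ the eigenvalues of $[2]$ on the Lie algebra of $Z(d)$ lie in $\{2,4,\dots,2^k\}$. Thus $[2]^{-j}$ tends to $0$ exponentially there.

\subsection{Towers}

\begin{definition}[Tower]\label{deftower} Let $X$ be a functor of compact metrizable spaces. An {\bf extension} of $X$ by a fibre functor $Z$ is a surjective morphism $E\to X$ of such functors, together with free continuous actions of $Z(d)$ on $E(d)$ whose orbits are the fibres, such that $L(z+w)=Lz+Lw$. A {\bf tower} is a finite sequence of extensions $X=X_r\to\dots\to X_0$, by fibre functors $Z_r,\dots,Z_1$, where every $X_0(d)$ is a point. Its {\bf Haar measure} $\mu$ on $X(d)$ is obtained by successive averaging over the fibres.
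\end{definition}

Extensions can be pulled back along morphisms. By Gleason's theorem \cite{Gl} a free action of a compact Lie group on a compact metrizable space defines a locally trivial principal bundle. So the spaces of a tower are closed topological manifolds. Induction along the tower shows that $X$ has degree at most $k$ and that $\mu$ has full support. If $X$ is pointed, then so are the $Z_i$. In that case $X(2d)\to X(d)\times X(d)$ is measure preserving, and so is the map $X(d)\to X(1)$ given by a primitive form. Indeed, the corresponding homomorphisms of the $Z_i$ are onto.

For $\xi\in X(0)$ let $X[\xi](d)$ be the set of points of $X(d)$ above $\xi$. This is a pointed tower whose fibre functors are the kernels of $Z_i(d)\to Z_i(0)$. Its Haar measures $\mu_\xi$ depend continuously on $\xi$ and integrate to $\mu$, again by induction along the tower. The map $X(d)\to X(0)$ is a composite of principal bundles, so it is a product over every closed ball in $X(0)$.

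If $X$ is pointed and $\xi\in X(b)$, we apply this notation to the tower $d\mapsto X(d+b)$. Thus
$$X[\xi](d)=\{x\in X(d+b):\pr_2x=\xi\}$$
is a pointed tower with fibre functors $Z_i\oplus D_bZ_i$.

The following construction drives both of our inductions. Let $E\to X$ be an extension of pointed towers by $Z$, and let $\xi\in E(b)$ have image $\bar\xi\in X(b)$. Let $Z$ act on $E[\xi]$ through $\iota_1$. Then
\begin{equation}\label{derived}
E[\xi]\longrightarrow E[\xi]/Z\longrightarrow X[\bar\xi]
\end{equation}
is an extension by $Z$ followed by an extension by $D_bZ$. The projection $\pr_1:E[\xi]\to E$ commutes with $Z$, and therefore
\begin{equation}\label{split}
E[\xi]\cong E\times_X(E[\xi]/Z).
\end{equation}

\subsection{Nil-models and cubes}

Recall that a filtered nilmanifold of degree at most $k$ is a quotient $N/\Gamma$ of a Lie group by a discrete subgroup, with closed subgroups $N=N_0=N_1\geq\dots\geq N_{k+1}=1$ such that $[N_i,N_j]\leq N_{i+j}$ and $\Gamma\cap N_i$ is cocompact in $N_i$. Its Host--Kra group of dimension $m$ consists of functions on the subsets of $[m]$. It is generated by the functions that equal some $c\in N_{|S|}$ on the supersets of some $S$ and equal $1$ elsewhere. The cubes of $N/\Gamma$ are the images of its elements. A map from an abelian group to $N/\Gamma$ is polynomial if it takes cubes to cubes.

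\begin{proposition}\label{models} Let $Y=N/\Gamma$ be a nil-model of degree at most $k$. Then every $Y(d)$ is a filtered nilmanifold of degree at most $k$, and $Y$ is a pointed tower with the same Haar measures. The forms $L_S=x+\sum_{i\in S}t_i$, $S\subseteq[m]$, map $N(m+1)$ onto the Host--Kra group of dimension $m$ of $Y(1)$.
\end{proposition}

\begin{proof} Let $K_i(d)\leq N(id)$ consist of the elements that become trivial when any one of the $i$ blocks of $d$ variables is killed. Let $N_i(d)\leq N(d)$ be its image under the sum of the blocks. Then $N_1=N$, and $N_{k+1}=1$ by the degree condition. Merging two blocks shows that $N_{i+1}\leq N_i$. If elements of $K_i$ and $K_j$ are placed on disjoint sets of variables, then their commutator lies in $K_{i+j}$. Hence $[N_i,N_j]\leq N_{i+j}$.

The group $K_i$ is the kernel of a homomorphism that maps $\Gamma$ into a discrete subgroup. So $K_i\Gamma$ is closed, and $\Gamma\cap K_i$ is cocompact in $K_i$. Consequently $N_i$ is the product of a compact set and a subgroup of $\Gamma$. It is therefore closed, and $\Gamma\cap N_i$ is cocompact in it.

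In a functor of groups every element $a$ is a product $\prod_Sa_S$, where $p_Ta_S=a_S$ for $T\supseteq S$ and $p_Ta_S=1$ otherwise. To see this, go through the sets $S$ in order of size, put $a_S=p_Sa$, and replace $a$ by $a_S^{-1}a$. In $N_i$ only sets with $|S|\leq k$ contribute. Hence $N_i/N_{i+1}(\Gamma\cap N_i)$ is a fibre functor, and $N/N_{i+1}\Gamma\to N/N_i\Gamma$ is an extension by it. The action of this fibre functor commutes with that of $N$. So the Haar measure of the tower is $N$-invariant.

Finally, decompose $a\in N(m+1)$ in the same way, using the idempotents that keep $x$ and the $t_i$ with $i\in S$. Then $L_Ta_S$ equals $L_Sa_S$ if $T\supseteq S$, and equals $1$ otherwise. For $S\neq\emptyset$ we have $L_Sa_S\in N_{|S|}(1)$, as one sees by merging $x$ with one of the $t_i$, $i\in S$. So $a$ is mapped into the Host--Kra group. Conversely, each generator of that group arises by placing an element of $K_{|S|}(1)$ on the variables $t_i$, $i\in S$, or an element of $N(1)$ on the variable $x$.
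\end{proof}

\subsection{Rigidity}

\begin{lemma}\label{rigid} For every pointed tower $X$ there is $\delta>0$ such that any two morphisms $u,u':V\to X$, from an arbitrary functor $V$, are equal if they are uniformly $\delta$-close on $V(k)$.
\end{lemma}

\begin{proof} Suppose that they agree in $X_{i-1}$. In $X_i$ they differ by a morphism $z:V\to Z_i$. On $V(k)$ it is uniformly small, so it has a uniformly small logarithm $\tilde z$. Both $[2]\tilde z(x)$ and $\tilde z([2]x)$ are small logarithms of $z([2]x)$, so they are equal. Hence $\tilde z(x)=[2]^{-j}\tilde z([2]^jx)\to0$. Thus $z$ vanishes on $V(k)$, and by the degree condition it vanishes everywhere.
\end{proof}

\begin{lemma}\label{deform} Let $U$ be a closed ball with centre $\xi$. Let $V$ be a functor of compact metrizable spaces with maps $V(d)\to U$ that are invariant under all matrices. Denote the fibre over $\xi$ by $V[\xi]$, and assume that each $V(d)$ is homeomorphic over $U$ to $U\times V[\xi](d)$. Let $E\to V$ be an extension by a pointed fibre functor $Z$. Then every morphism $V[\xi]\to E$ that is a section extends to a morphism $V\to E$ that is a section.
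\end{lemma}

\begin{proof} By homotopy invariance of principal bundles the section extends to a continuous section $s:V(d)\to E(d)$ for each $d$. The function $Ls(x)-s(Lx)$ takes values in $Z$ and vanishes on $V[\xi]$. It has a unique continuous lift $c_L$ to the Lie algebra that vanishes on $V[\xi]$. By uniqueness of such lifts,
$$c_{ML}(x)=Mc_L(x)+c_M(Lx).$$
Since $L$ commutes with $[2]$, we get $Lc_{[2]}(x)-c_{[2]}(Lx)=[2]c_L(x)-c_L([2]x)$. The series
$$v(x)=\sum_{j\geq0}[2]^{-j-1}c_{[2]}([2]^jx)$$
converges uniformly on each $V(d)$ and vanishes on $V[\xi]$. The series for $Lv(x)-v(Lx)$ telescopes to $c_L(x)$. So $s-\exp v$ is the required morphism.
\end{proof}

\begin{corollary}\label{retract} Let $X$ be a tower and $\xi\in X(0)$. The part of $X$ above a closed ball around $\xi$ has a morphism to $X[\xi]$ that is the identity on $X[\xi]$.
\end{corollary}

\begin{proof} Construct the morphism one level of the tower $X[\xi]$ at a time, applying Lemma \ref{deform} to the pullback of the next extension.
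\end{proof}

\subsection{The translation groups}

\begin{definition} Let $Y$ be a pointed tower. A {\bf translation} with $b$ parameters is a family $a$ of continuous maps $a_L:Y(d)\to Y(d)$, indexed by all integer $d\times b$ matrices $L$ with $d\geq0$, such that
\begin{enumerate}
\item $M\circ a_L=a_{ML}\circ M$, and $a_0$ is the identity,
\item $a_L$ descends to every level $Y_i(d)$, and there it commutes with $Z_i(d)$.
\end{enumerate}
We denote the set of these families by $G_Y(b)$.
\end{definition}

By the second condition each $a_L$ is a measure preserving homeomorphism. Thus $G_Y(b)$ is a second countable topological group under composition and uniform convergence of each $a_L$. The rule $(Ma)_L=a_{LM}$ makes $G_Y$ a pointed functor. The group $G_Y(b)$ acts on $Y(b)$ by $a\cdot y=a_I(y)$, and $M(a\cdot y)=(Ma)\cdot My$. Let $\Gamma_Y(b)$ be the stabilizer of $0$.

A translation is encoded by a single morphism $\sigma_a:Y\to Y[a\cdot0]$, through the formulas
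\begin{equation}\label{sigma}
\sigma_a(y)=a_{\iota_2}(\iota_1y),\qquad a_L(y)=(I\ L)\,\sigma_a(y).
\end{equation}
We have $\pr_1\sigma_a(y)=y$ and $(I\oplus p_S)\sigma_a=\sigma_{p_Sa}$. Since $Y$ has degree at most $k$, it follows that $G_Y$ has degree at most $k$.

Let $E\to Y$ be an extension by a pointed fibre functor $Z$. For $a\in G_Y(b)$ and a point $\xi\in E(b)$ above $a\cdot0$, let $T_{a,\xi}\to Y$ be the pullback along $\sigma_a$ of the extension $E[\xi]/Z\to Y[a\cdot0]$ in (\ref{derived}). It is an extension by $D_bZ$. By a {\bf tower over $Y$} we mean a pointed tower obtained from $Y$ by further extensions.

\begin{lemma}\label{liftone} Let $Y'$ be a tower over $Y$ that has a morphism to $T_{a,\xi}$ over $Y$. Then every translation $a'$ of $Y'$ that covers $a$ lifts to a translation $\tilde a$ of $E'=Y'\times_YE$ with $\tilde a\cdot0=(a'\cdot0,\xi)$.
\end{lemma}

\begin{proof} By (\ref{split}) the given morphism defines a morphism $\tilde\sigma:E'\to E[\xi]$ that covers $\sigma_a$, commutes with $Z$, and satisfies $\pr_1\tilde\sigma(y',w)=w$. Put
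$$\tilde a_L(y',w)=\bigl(a'_L(y'),\,(I\ L)\,\tilde\sigma(y',w)\bigr).$$
This lies in $E'$ by (\ref{sigma}). It commutes with $Z$ because $(I\ L)\iota_1=I$, and it is the identity for $L=0$. The relation $M\tilde a_L=\tilde a_{ML}M$ follows from $M(I\ L)=(I\ ML)(M\oplus I)$. Finally $\tilde\sigma(0)=\iota_2\xi$, which gives the value of $\tilde a\cdot0$.
\end{proof}

\begin{lemma}\label{lie} The group $G_Y(b)$ is a Lie group, $\Gamma_Y(b)$ is discrete, and $a\mapsto a\cdot0$ is a local homeomorphism to $Y(b)$. Every element of the identity component of $G_Y(b)$ lifts to every extension of $Y$ by a pointed fibre functor.
\end{lemma}

\begin{proof} Discreteness follows from Lemma \ref{rigid} applied to the morphisms $\sigma_a:Y\to Y[0]$.

We claim that there is a continuous family $a^\xi\in G_Y(b)$, defined for $\xi$ near $0$ in $Y(b)$, with $a^0=1$ and $a^\xi\cdot0=\xi$. Suppose that this holds for $Y$, and let $E\to Y$ be an extension by a pointed $Z$. Let $U$ be a small ball around $0$ in $E(b)$. The extensions $T_{a^{\bar\xi},\xi}$, $\xi\in U$, form an extension of $U\times Y$ by $D_bZ$. Over $\xi=0$ it has the section induced by $\iota_1:E\to E[0]$. We extend this section by Lemma \ref{deform}. The formula in Lemma \ref{liftone}, with $Y'=Y$, then gives a family for $E$ that lifts the family for $Y$. The claim follows by induction along the tower.

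If $a$ is close to $1$ and $\xi=a\cdot0$, then $(a^\xi)^{-1}a$ is a small element of $\Gamma_Y(b)$, so $a=a^\xi$. Hence the orbit map is a local homeomorphism. The group $G_Y(b)$ is then locally Euclidean, so it is a Lie group \cite{MZ}. We have also shown that the elements that lift to $E$ form an open subgroup.
\end{proof}

\begin{lemma}\label{trans} If $G_Y(k)$ is transitive on $Y(k)$, then $Y=G_Y/\Gamma_Y$ is a nil-model of degree at most $k$, with the same Haar measures.
\end{lemma}

\begin{proof} It remains to prove transitivity on every $Y(d)$. Let $y\in Y(d)$, and list the sets $S\subseteq[d]$ with $|S|\leq k$ in order of size. Suppose that $p_Ty=0$ for all $T$ before $S$. Since $p_S$ factors through $k$ variables, there is $a\in G_Y(d)$ with $p_Sa=a$ and $a\cdot0=p_Sy$. For each $i\in S$ in turn, replace $a$ by $a\,(p_{S\setminus\{i\}}a)^{-1}$. The second factor fixes $0$, so both properties persist. Afterwards $p_Ta=1$ whenever $T\not\supseteq S$. Hence $p_T(a^{-1}\cdot y)=0$ for $T=S$ and for all earlier $T$. At the end of the list we have moved $y$ to $0$, because $Y$ has degree at most $k$.
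\end{proof}

\subsection{Covering a tower by a nil-model}

\begin{lemma}\label{homog} Let $Y$ be a pointed tower. Let $H\leq G_Y(k)$ be transitive on $Y(k)$ and generated by the identity component of $G_Y(k)$ together with finitely many elements. Let $E\to Y$ be an extension by a pointed fibre functor $Z$. Then there is a tower $Y'$ over $Y$ such that, for $E'=Y'\times_YE$, the preimage of $H$ in $G_{E'}(k)$ maps onto $H$ and is transitive on $E'(k)$.
\end{lemma}

\begin{proof} We use induction on the degree of $Z$. In degree $0$ we have $Z=0$, and we take $Y'=Y$.

Let $a_1,\dots,a_r$ be the extra generators of $H$, and choose $\xi_i\in E(k)$ above $a_i\cdot0$. The fibre product $T$ of the $T_{a_i,\xi_i}$ over $Y$ is an extension by $(D_kZ)^r$, which has lower degree than $Z$. By induction there is a tower $Y'=Y''\times_YT$ such that the preimage $H'$ of $H$ in $G_{Y'}(k)$ is transitive and maps onto $H$.

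The elements of $H'$ that lift to $E'$ form a subgroup. It contains all elements above the identity component of $G_Y(k)$ by Lemma \ref{lie}, and all elements above the $a_i$ by Lemma \ref{liftone}. Since $H'$ maps onto $H$, these elements generate $H'$. So all of $H'$ lifts. The lifts are transitive on the set of fibres of $E'(k)\to Y'(k)$. The translations $w\mapsto Lz+w$ with $z\in Z(k)$ cover the identity and are transitive on each fibre.
\end{proof}

Call a morphism of pointed towers $Y\to X$ a {\bf fibration} if it is a composite of extensions by pointed fibre functors, and averaging over their fibres turns the Haar measure of $X$ into that of $Y$. Composites of fibrations are fibrations. If $Y\to X$ is a fibration and $E\to X$ is an extension of pointed towers, then $Y\times_XE\to E$ is a fibration by Fubini's theorem.

\begin{proposition}\label{cover} Every pointed tower $X$ is the target of a fibration from a tower that is a nil-model of degree at most $k$.
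\end{proposition}

\begin{proof} Suppose that $Y\to X_{i-1}$ is a fibration and that $G_Y(k)$ is transitive on $Y(k)$. The identity component has open orbits, so it has finitely many. Hence there is a group $H$ as in Lemma \ref{homog}. Apply that lemma to $E=Y\times_{X_{i-1}}X_i$. Then $E'\to E\to X_i$ is a fibration and $G_{E'}(k)$ is transitive. Induction on $i$ and Lemma \ref{trans} finish the proof.
\end{proof}

\section{The structure theorem and the limit theorem}

In this section $A_n$ is a sequence of finite abelian groups and $\omega$ is an arbitrary nonprincipal ultrafilter on $\mathbb{N}$. Limits in $n$ are taken along $\omega$, and statements involving $n$ are meant to hold on a set in $\omega$. A sequence of morphisms $u_n:A_n\to X$ into a pointed tower is {\bf equidistributed} if $\disc(u_n)\to0$, where $\disc$ is defined as for nil-models.

\subsection{Fixing some of the variables}

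\begin{lemma}\label{cond} Let $u_n:A_n\to X$ be equidistributed. For $h\in A_n^b$ let $\nu_{n,h}$ be the distribution of $u_n(x,h)$ for random $x\in A_n^d$. Then $\EE_h\,\mathrm{dist}(\nu_{n,h},\mu_{u_n(h)})\to0$.
\end{lemma}

\begin{proof} It is enough to test one continuous function $\Psi$ on $X(d+b)$. After subtracting a continuous function on $X(b)$ we may assume that $\int\Psi\,d\mu_\xi=0$ for all $\xi$. The quantity $\EE_h|\EE_x\Psi(u_n(x,h))|^2$ is the average of a continuous function of $u_n(x,x',h)\in X(2d+b)$. It tends to the Haar integral of that function. Since $X[\xi](2d)\to X[\xi](d)^2$ preserves measure, this integral equals $\int|\int\Psi\,d\mu_\xi|^2d\mu(\xi)=0$.
\end{proof}

\subsection{From approximate to exact relations}

Let $W\to Y$ be an extension of pointed towers by $Z$, and let $\chi$ be a character of $Z(d)$. A {\bf $\chi$-function} is a continuous function $\Phi:W(d)\to\mathbb{C}$ with $\Phi(z+w)=\chi(z)\Phi(w)$. It is essential that the constant in the next lemma does not depend on the tower.

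\begin{lemma}\label{gap} There is $\theta_k>0$, depending only on $k$, with the following property. Let $w_n:A_n\to W$ be morphisms whose projections to $Y$ are equidistributed. Suppose that $\chi\neq1$ and that some $\chi$-function $\Phi$ satisfies
$$|\Phi|\leq2,\qquad\lim_n\EE_{x\in A_n^d}|\Phi(w_n(x))-1|\leq\theta_k.$$
Then the $w_n$ take values in a subfunctor $W'\subseteq W$ that is an extension of $Y$ by a proper closed subfunctor of $Z$.
\end{lemma}

\begin{proof} Let $\cC$ be complex conjugation. For a function $\phi$ on $A_n^d$ define the dual function
$$\cD\phi(x)=\EE_{t_1,\dots,t_{k+1}\in A_n^d}\prod_{\emptyset\neq S\subseteq[k+1]}\cC^{|S|-1}\phi(L_S(t,x)),\qquad L_S(t,x)=x+\sum_{i\in S}t_i.$$
For each fixed $x$ the points $L_S(t,x)$, $S\neq\emptyset$, are uniform and pairwise independent. Write $\phi=1+(\phi-1)$ and expand the product. The terms with at most one factor $\phi-1$ average to a constant. So if $|\phi|\leq2$ and $\|\phi-1\|_1\leq\theta$, then there is a number $c$ with
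\begin{equation}\label{newton}
|c-1|\leq C\theta,\qquad\|\cD\phi-c\|_\infty\leq C\theta^2,
\end{equation}
where $C\geq1$ depends only on $k$. Put $\theta_k=1/(4C)$.

On $W((k+1)d+d)$ consider the function $v\mapsto\prod_{S\neq\emptyset}\cC^{|S|-1}\Phi(L_Sv)$. By (\ref{alt}), adding $z$ to $v$ multiplies it by $\chi(\pr_2z)$. Hence it is a continuous function $\Psi(w,y)$ of $w=\pr_2v\in W(d)$ and of the image $y$ of $v$ in $Y$. Define
$$\cD\Phi(w)=\int\Psi(w,y)\,d\mu_{\bar w}(y),$$
where $\bar w$ is the image of $w$ in $Y(d)$. This is again a $\chi$-function. Lemma \ref{cond} for $Y$ and the uniform continuity of $\Psi$ give
\begin{equation}\label{dual}
\|(\cD\Phi)\circ w_n-\cD(\Phi\circ w_n)\|_1\to0.
\end{equation}

Let $\nu$ be the limit distribution of $w_n$ on $W(d)$, and let $\theta=\int|\Phi-1|\,d\nu\leq\theta_k$. The support of $\nu$ projects onto $Y(d)$, and the modulus of a $\chi$-function is constant on fibres. So every $\chi$-function attains its maximum modulus on this support. By (\ref{newton}) and (\ref{dual}), for a suitable constant $c$ the $\chi$-function $\Phi_1=\cD\Phi/c$ satisfies
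$$|\Phi_1-1|\leq2C\theta^2\leq\theta/2\quad\text{on the support of }\nu.$$
In particular $|\Phi_1|\leq2$ everywhere, and we can iterate. The iterates converge uniformly on the support of $\nu$, and therefore on all of $W(d)$. Their limit is a $\chi$-function $\Phi_*$ that equals $1$ on the support of $\nu$. Thus $|\Phi_*|=1$ everywhere.

By (\ref{alt}) the full product $\prod_{S\subseteq[k+1]}\cC^{|S|}\Phi_*(L_Sv)$ is a continuous function on $Y((k+2)d)$. Along $w_n$ it tends to $1$ in mean. By equidistribution in $Y$ it is identically $1$. Hence $\phi_n=\Phi_*\circ w_n$ satisfies $\cD\phi_n=\phi_n$ exactly, and (\ref{newton}) shows that $\phi_n\to1$ uniformly. The function $\psi_n=\phi_n/\phi_n(0)$ is also fixed by $\cD$, and $\psi_n(0)=1$. So (\ref{newton}) gives $\|\psi_n-1\|_\infty\leq2C\|\psi_n-1\|_\infty^2$, which forces $\psi_n=1$. Therefore $\phi_n$ is the constant $\Phi_*(0)$, and this constant must be $1$.

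Now put
$$W'(d')=\{w\in W(d'):\Phi_*(Lw)=1\text{ for all }d\times d'\text{ matrices }L\}.$$
This is a closed subfunctor containing the image of $w_n$. Its projection to $Y(d')$ is closed and has Haar measure $1$, so it is all of $Y(d')$. Its fibres are orbits of $Z'(d')=\{z:\chi(Lz)=1\text{ for all }L\}$, and $Z'\neq Z$ because $\chi\neq1$.
\end{proof}

\subsection{Factorization}

\begin{proposition}\label{factor} Let $u_n:A_n\to X$ be arbitrary morphisms into a pointed tower. Then there are a pointed tower $Y$, a morphism $\pi:Y\to X$ and equidistributed morphisms $y_n:A_n\to Y$ such that $u_n=\pi\circ y_n$.
\end{proposition}

\begin{proof} We go up the tower and pull back each extension to the equidistributed tower found for the previous level. So it suffices to factor morphisms $v_n:A_n\to E$, where $E\to X$ is an extension of pointed towers by $Z$ and the projections $u_n:A_n\to X$ are already equidistributed. We prove this for all $X$ and $E$ at once, by induction on the degree of $Z$. By the descending chain condition we may also assume it for all proper closed subfunctors of $Z$. If $v_n$ is equidistributed, and in particular if $Z=0$, there is nothing to prove.

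Otherwise, for some $d$, the limit distribution of $v_n$ on $E(d)$ differs from the Haar measure. The $\chi$-functions, for all characters $\chi$ of $Z(d)$, span a dense subspace of $C(E(d))$. So one of them, say $F$, distinguishes the two measures. We have $\chi\neq1$ because $u_n$ is equidistributed. Thus $\int F\,d\mu=0$, and after rescaling $\EE_xF(v_n(x))\to1$.

Let $m$ be a large integer and let $b=md$. Let $M_i$ be the matrix $(x,h_1,\dots,h_m)\mapsto x+h_i$, and define $\Phi_0(w)=\frac1m\sum_{i=1}^mF(M_iw)$ on $E(d+b)$. For fixed $x$ the points $x+h_i$ are uniform and independent, so
$$\lim_n\EE_h\EE_x|\Phi_0(v_n(x,h))-1|^2\leq\|F\|_\infty^2/m.$$
Fix $m$ so large that at least half of all $h\in A_n^b$ satisfy
\begin{equation}\label{sample}
\EE_x|\Phi_0(v_n(x,h))-1|\leq\theta_k.
\end{equation}
By Lemma \ref{cond} and Markov's inequality we can choose $h=h^{(n)}$ in this half so that, for every $d'$, the distribution of $u_n(\cdot,h^{(n)})$ on $A_n^{d'}$ is at distance $o(1)$ from $\mu_{u_n(h^{(n)})}$. (Apply Markov's inequality to the sum of these distances with weights $2^{-d'}$.)

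Let $\xi=\lim v_n(h^{(n)})\in E(b)$. Compose $v_n(\cdot,h^{(n)})$ with the morphism of Corollary \ref{retract} for the tower $d'\mapsto E(d'+b)$. We obtain morphisms $v'_n:A_n\to E[\xi]$ that are uniformly $o(1)$-close to $v_n(\cdot,h^{(n)})$ on each $A_n^{d'}$. By the choice of $h^{(n)}$ their projections to $X[\bar\xi]$ are equidistributed.

The extension $E[\xi]/Z\to X[\bar\xi]$ has the fibre functor $D_bZ$, which has lower degree than $Z$. By induction the projections of $v'_n$ to $E[\xi]/Z$ factor through equidistributed morphisms $y_n:A_n\to Y$. Let $W\to Y$ be the pullback of $E[\xi]\to E[\xi]/Z$, and let $w_n=(y_n,v'_n)$. This is an extension by $Z$. Since $M_i\iota_1=I$, the function $\Phi=\Phi_0/\max(1,|\Phi_0|/2)$ defines a $\chi$-function on $W(d)$. By (\ref{sample}) it satisfies the hypothesis of Lemma \ref{gap}.

Hence $w_n$ takes values in an extension of $Y$ by a proper closed subfunctor of $Z$. By induction $w_n$ factors through an equidistributed sequence. The composite $W\to E[\xi]\to E$, whose last arrow is $\pr_1$, takes $w_n$ to a morphism that is uniformly $o(1)$-close to $v_n$ on $A_n^k$. By Lemma \ref{rigid} this morphism equals $v_n$.
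\end{proof}

\subsection{Constructing morphisms on covers}

\begin{lemma}\label{liftcover} Let $E\to X$ be a fibration and let $u_n:A_n\to X$ be equidistributed. Then there are covers $\tau_n:B_n\to A_n$ and equidistributed morphisms $B_n\to E$ that lift $u_n\circ\tau_n$.
\end{lemma}

\begin{proof} We may assume that $E\to X$ is a single extension by a pointed $Z$.

We first find some lift of one morphism $u:A\to X$. Let the entries of $x\in A^r$ generate $A$, let $m=|A|$, and put $q=m+1$. By Lemma \ref{poly} a nonzero integer is a multiple of $[q]-1$ in the ring generated by $[q]$. So $[q]-1$ maps the identity component of $Z(d)$ onto itself, and $z$ has finite order whenever $([q]-1)z$ does.

Choose $w\in E(r)$ above $u(x)$. Since $qx=x$, the difference $[q]w-w$ lies in $Z(r)$. This group is the sum of a torus and a finite group. So, after moving $w$ in its fibre, we may assume that $[q]w-w$ has finite order. Let $M_0$ and $M_1$ be the $2r\times r$ matrices $x\mapsto(x,0)$ and $x\mapsto(x,mx)$, and put $c=M_1w-M_0w\in Z(2r)$. Then
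$$([q]-1)c=M_1([q]w-w)-M_0([q]w-w),$$
so $c$ has finite order. For $d\times r$ matrices $L,L'$ we have $(L+mL')w-Lw=(L\ L')c$. The right side vanishes for $L'=0$, and by Lemma \ref{poly} it has a period $m'$ in $L'$ that does not depend on $d$. Hence $Lw$ depends only on $L$ modulo $mm'$. Thus $L\mapsto Lw$ is a morphism from the cover $A'=\ZZ_{mm'}^r$ of $A$, and it lifts $u$.

Next we construct equidistributed morphisms into $Z$. Let $z_1,z_2,\dots$ list the torsion points of $Z(k)$, each infinitely often. By Lemma \ref{poly} the formula $(L_1,\dots,L_n)\mapsto\sum_{j\leq n}L_jz_j$, for $d\times k$ matrices $L_j$, defines a morphism $\zeta_n:C_n\to Z$, where $C_n=\ZZ_{m_n}^{kn}$ for a suitable $m_n$. Let $\chi\neq1$ be a character of $Z(d)$. The images of $Z(k)$ generate $Z(d)$, and torsion points are dense. So $\chi(Lz)\neq1$ for some $L$ and some torsion point $z$. Since $\chi(0z)=1$, we have $|\EE_L\chi(Lz)|<1$. Therefore $\EE\,\chi(\zeta_n)=\prod_{j\leq n}\EE_L\chi(Lz_j)\to0$, and $\zeta_n$ is equidistributed.

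Finally let $v_n:A'_n\to E$ be the lifts found above, and put $B_n=A'_n\times C_n$. The morphisms $(x,x')\mapsto\zeta_n(x')+v_n(x)$ have limit distributions that are $Z$-invariant and project to the Haar measures of $X$. So they are equidistributed.
\end{proof}

\begin{corollary}\label{nilfactor} Let $u_n:A_n\to X$ be morphisms into a pointed tower. Then there are a nil-model $Y$ of degree at most $k$, a morphism $\pi:Y\to X$, covers $\tau_n:B_n\to A_n$ and equidistributed morphisms $g_n:B_n\to Y$ with $u_n\circ\tau_n=\pi\circ g_n$.
\end{corollary}

\begin{proof} Apply Proposition \ref{factor}, then Proposition \ref{cover}, then Lemma \ref{liftcover}.
\end{proof}

\subsection{Proof of the uniform structure theorem}\label{inputs}

We use standard facts on compact finite rank (CFR) nilspaces from \cite{ACS,Can}. A nilspace morphism is a map that takes cubes to cubes. A $k$-step CFR nilspace $\sX$ has factors $\sX=\sX_k\to\dots\to\sX_0$. Here $\sX_i\to\sX_{i-1}$ is a principal bundle under a compact abelian Lie group $\mathsf{Z}_i$. The lifts to $\sX_i$ of a nilspace morphism $\ZZ^d\to\sX_{i-1}$ form one orbit of the group of polynomials $\ZZ^d\to\mathsf{Z}_i$ of degree at most $i$. Lifts exist, because morphisms from $\ZZ^d$ lift through every fibration of nilspaces \cite[Appendix A]{CGS0}.

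We also use the following part of \cite[Theorem 1.5]{CS}. Fix an enumeration of the CFR nilspaces and a metric on each of them.

\begin{quote}\it For all $k$, $\epsilon>0$ and $D:\mathbb{N}\to\RR^+$ there is $m_0$ with the following property. Every $f:A\to\DD$ on a finite abelian group can be written as $F\circ\phi+f_e+f_r$, where for some $m\leq m_0$ the map $\phi$ is a nilspace morphism into a $k$-step nilspace among the first $m$ in the enumeration, $F$ is $m$-Lipschitz, $|F\circ\phi|\leq1$, $\|f_e\|_1\leq\epsilon$ and $\|f_r\|_{U^{k+1}}\leq D(m)$.
\end{quote}

By truncation we may take $F$ to have values in $\DD$.

\begin{lemma}\label{start} For $f_n:A_n\to\DD$ and $\epsilon>0$ there are a pointed tower $X$, a continuous $F:X(1)\to\DD$ and morphisms $u_n:A_n\to X$ such that $f_n=F\circ u_n+e_n+r_n$ with $\|e_n\|_1\leq\epsilon$ and $\|r_n\|_{U^{k+1}}\to0$.
\end{lemma}

\begin{proof} Consider the decompositions of $f_n$ as above with parameters $m$ and $\epsilon/2$, with no condition on $f_r$. Let $\beta_n(m)$ be the minimum of $1$ and the infimum of $\|f_r\|_{U^{k+1}}$ over them. If $\beta(m)=\lim_n\beta_n(m)$ were positive for all $m$, then $D=\beta/2$ would contradict the quoted theorem. So $\beta(m)=0$ for some $m$. By the Arzel\`a--Ascoli theorem we obtain one $k$-step nilspace $\sX$, one continuous $F:\sX\to\DD$, and nilspace morphisms $\phi_n:A_n\to\sX$ such that $f_n=F\circ\phi_n+e_n+r_n$, with $\|e_n\|_1\leq\epsilon/2+o(1)$ and $\|r_n\|_{U^{k+1}}\to0$.

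Let $\tilde X(d)$ be the compact space of nilspace morphisms $\psi:\ZZ^d\to\sX$, and put $(L\psi)(v)=\psi(vL)$ for row vectors $v$. By the facts recalled above, $\tilde X$ is a tower with $\tilde X(0)=\sX$. The formula $\tilde u_n(x)(v)=\phi_n(vx)$ defines a morphism $\tilde u_n:A_n\to\tilde X$. Let $\xi=\lim\phi_n(0)$ and $X=\tilde X[\xi]$. Corollary \ref{retract} gives morphisms $u_n:A_n\to X$ that are uniformly $o(1)$-close to $\tilde u_n$ on $A_n$. We use the function $\psi\mapsto F(\psi(1))$ on $X(1)$ and absorb the error into $e_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] It is enough to treat functions with values in $\mathbb{Q}(i)\cap\DD$, with $\epsilon/2$ in place of $\epsilon$. List all such pairs $(A_n,f_n)$ up to isomorphism, each infinitely often. For a pair $(Y,F)$ let $I(Y,F)$ be the set of $n$ for which $f_n$ has a decomposition of the required kind with this pair.

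Suppose that no finite union of these sets is $\mathbb{N}$. Then all finite intersections of their complements are infinite, so the complements lie in a nonprincipal ultrafilter $\omega$. Lemma \ref{start} and Corollary \ref{nilfactor} for this $\omega$ produce a pair with $I(Y,F)\in\omega$, which is a contradiction. For the statement about towers we use Proposition \ref{factor} in place of Corollary \ref{nilfactor}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{count}] Since $g(L_ix)=L_ig(x)$, the number $t(L,f_s)=t(L,F\circ g)$ is the integral of the continuous function $\prod_iF(L_iy)$ against the distribution of $g$ on $Y(d)$. This proves the first claim.

If $L$ is nondegenerate on $A$, then $L_i$ maps the kernel of $L_j$ in $A^d$ onto $A$ for each $j\neq i$. Apply the Cauchy--Schwarz inequality along these $m-1$ kernels. This gives the usual bound $|\EE_x\prod_jf_j(L_jx)|\leq\|f_i\|_{U^{m-1}}$ whenever $|f_j|\leq1$ for $j\neq i$. The same average is at most $\|f_i\|_1$. Hence for $m\leq k+2$, and for $\DD$-valued functions $f,f'$ with $f-f'=f_e+f_r$, telescoping gives
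\begin{equation}\label{neumann}
|t(L,f)-t(L,f')|\leq m\bigl(\|f_e\|_1+\|f_r\|_{U^{k+1}}\bigr).
\end{equation}
This proves the second claim.
\end{proof}

\subsection{Limits of functions on abelian groups}

\begin{proof}[Proof of Theorem \ref{limit}] We construct nil-models $Y^j$ of degree at most $j$, covers $B_n^j\to A_n$ and equidistributed morphisms $g_n^j:B_n^j\to Y^j$. We start with the one-point model and $B_n^0=A_n$.

At stage $j$ apply Lemma \ref{start} with $k=j$ and $\epsilon=1/j$, obtaining $u_n:A_n\to X$. Together with $g_n^{j-1}$ this gives morphisms from $B_n^{j-1}$ to $Y^{j-1}\times X$, which is a pointed tower by Proposition \ref{models}. Corollary \ref{nilfactor} now produces $Y^j$, $B_n^j$ and $g_n^j$. The morphism $Y^j\to Y^{j-1}$ takes an equidistributed sequence to an equidistributed sequence, so it preserves measure. We also get a continuous $F_j:Y^j(1)\to\DD$ such that $F_j\circ g_n^j$ descends to a function $f_{n,j}$ on $A_n$. The difference $f_n-f_{n,j}$ is the sum of a function of $L^1$ norm at most $1/j$ and a function whose $U^{j+1}$ norm tends to $0$.

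Let $Y$ be the inverse limit. By weak compactness and Mazur's lemma there are finite convex combinations $F'_j$ of the functions $F_i$, $i\geq j$, that converge in $L^2(Y(1))$ to a limit object $F$. Let $L$ be a system of $m$ forms as in the theorem. Apply (\ref{neumann}) to the corresponding convex combinations of the $f_{n,i}$. For $j\geq m$ this gives
$$|\lim_nt(L,f_n)-t(L,F'_j)|\leq m/j.$$
Primitive forms preserve measure, so $t(L,F'_j)\to t(L,F)$. Thus $t(L,f_n)\to t(L,F)$ along $\omega$. There are countably many systems, so the convergence also holds along a subsequence.

Conversely, a limit object $F$ is the $L^1$ limit of continuous $\DD$-valued functions $F_j$ defined on finite stages of its inverse system. By Proposition \ref{models} each stage has a fibration to the one-point tower. By Lemma \ref{liftcover} it receives morphisms from finite abelian groups with arbitrarily small discrepancy. Choose such a morphism $g_j$ with $|t(L,F_j\circ g_j)-t(L,F_j)|\leq1/j$ for the first $j$ systems in some enumeration. Then $f_j=F_j\circ g_j$ is the required sequence.
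\end{proof}

\section{The quartic case}

We now prove Theorem \ref{negative}. Limits in this section are ordinary limits. We fix a prime $p$ and write $\ee(t)=\exp(2\pi it)$.

\subsection{A nilspace with two Heisenberg bundles}

The Heisenberg group on $\RR^r\times\RR^r\times\RR$ has the multiplication
$$(u,v,z)(u',v',z')=(u+u',\,v+v',\,z+z'+u\cdot v')$$
and the lattice $\ZZ^{2r+1}$. We give $z$ weight $4$, and give $u_i$ and $v_i$ positive weights with sum $4$. The $j$-th group of the filtration is spanned by the coordinates of weight at least $j$. Polynomial maps from $\ZZ^d$ to the resulting nilmanifold lift to the group, by the lifting property recalled in Section \ref{inputs}. They are therefore exactly the maps given by real polynomials $(u,v,z)$ whose degrees are at most their weights. A vector $h$ is a period of such a map if and only if
\begin{equation}\label{period}
\partial_hu,\qquad\partial_hv,\qquad\partial_hz-u\cdot\partial_hv\qquad\text{are integer valued,}
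\end{equation}
where $\partial_hf(x)=f(x+h)-f(x)$.

Let $\mathsf{B}$ be the filtered abelian group with the following coordinates:
\begin{align*}
\text{weight }1:&\quad\zeta,\zeta'\in\TT,\quad\lambda\in\ZZ_{p^2};\\
\text{weight }2:&\quad\alpha,\beta\in\TT,\quad Q\in\ZZ_{p^2};\\
\text{weight }3:&\quad P\in\TT.
\end{align*}
The function $R=Q\lambda/p^2+pP$ is a $\TT$-valued polynomial of degree $3$ on $\mathsf{B}$. Each Heisenberg nilmanifold is a circle bundle over the torus with coordinates $(u,v)$. We pull back two of these bundles to $\mathsf{B}$, along the maps
\begin{equation}\label{two}
u=(R,\alpha),\ v=(\zeta,\beta)\qquad\text{and}\qquad u=R,\ v=\zeta'.
\end{equation}
Let $\sX$ be their fibre product. It is an extension of $\mathsf{B}$ by $\TT^2$ of degree $4$, and hence a $4$-step CFR nilspace. A nilspace morphism into $\sX$ consists of polynomial maps into $\mathsf{B}$ and into the two Heisenberg nilmanifolds that satisfy (\ref{two}).

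Let $\ell=3n$ and $J=\{1,4,\dots,\ell-2\}$. We use integer variables $w_1,\dots,w_\ell$ and $x_j,y_j$ for $j\in J$, and we put $x_j=y_j=0$ for $j\notin J$. With $\rho_i=w_i/p^{i+1}$ and $c_i=\sum_{j\geq i}x_jy_j$, define
\begin{equation}\label{coords}
\begin{gathered}
\zeta=\sum_{i=1}^\ell\rho_i,\qquad\zeta'=\rho_\ell,\qquad\lambda=w_1,\\
\alpha=\sum_{i=1}^\ell x_i\rho_i,\qquad\beta=-\sum_{i=1}^\ell y_{i-1}\rho_i,\qquad Q=c_1,\qquad P=\frac1p\sum_{i=2}^\ell c_i\rho_i.
\end{gathered}
\end{equation}
Then $R=\sum_{i=1}^\ell c_i\rho_i$.

\begin{lemma}\label{exists} For a sufficiently large $D=D(n)$, the formulas (\ref{coords}) extend to a nilspace morphism
$$\phi_n:A_n=\ZZ_{p^D}^{J}\times\ZZ_{p^D}^{J}\times\prod_{i=1}^\ell\ZZ_{p^{2i}}\longrightarrow\sX.$$
\end{lemma}

\begin{proof} For each of the two bundles write $u(w)\cdot v(w')=\sum_{i,j}b_{ij}\rho_i\rho'_j$, with $x$ and $y$ held fixed. The coefficients have degree at most $2$ in $(x,y)$. For the first bundle $b_{ij}=c_i-x_iy_{j-1}$. No two elements of $J$ differ by $2$, so $b_{i,i+1}=c_{i+1}=b_{i+1,i}$. For the second bundle $b_{i\ell}=c_i$ and the other entries vanish. Since $c_{\ell-1}=0$, we again have $b_{i,i+1}=b_{i+1,i}$. In both cases put
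$$z=\sum_{i>j}b_{ij}\rho_i\rho_j+\frac12\sum_jb_{jj}\rho_j(\rho_j-p^{j-1}).$$
This polynomial has degree at most $4$. Let $h$ be the vector that adds $p^{2j}$ to $w_j$, and so adds $p^{j-1}$ to $\rho_j$. It is a period of the map into $\mathsf{B}$, and
$$\partial_hz-u\cdot\partial_hv=\sum_{i<j}(b_{ji}-b_{ij})\,p^{j-i-2}\,w_i.$$
The term with $i=j-1$ vanishes and the other terms are integers. So (\ref{period}) holds. All the polynomials involved have coefficients in $\ZZ[1/p]$ as polynomials in $x,y,w$ and the integers $\binom{w_j}{2}$. Hence (\ref{period}) also holds for the periods $p^D$ in $x$ and $y$ when $D$ is large.
\end{proof}

\subsection{A quadratic form that cannot be translated}

Subscripts $s,t,i,j$ on a polynomial in $(w,s,t)\in\ZZ^\ell\times\ZZ^2$ will denote unit differences in the variables $s,t,w_i,w_j$. The $r$-fold differences of a polynomial of degree at most $r$ are constant, symmetric and multilinear in the directions.

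\begin{lemma}\label{stuck} Let $\psi:\ZZ^\ell\times\ZZ^2\to\sX$ be a nilspace morphism such that
\begin{enumerate}
\item $\psi(w,s,t)$ has period $p^{2i}$ in $w_i$ for every $i$,
\item $\psi(w,s,0)=\psi(w,0,t)=\psi(w,0,0)$,
\item the coordinates $\zeta,\zeta',\lambda$ of $\psi$ have the same linear parts in $w$ as in (\ref{coords}).
\end{enumerate}
Then the coordinate $Q$ of $\psi$ satisfies $Q_{st}\equiv0\pmod p$.
\end{lemma}

\begin{proof} Lift the first Heisenberg component of $\psi$ to real polynomials $R,\alpha,\zeta,\beta,z$. Take the last expression in (\ref{period}) for the period $p^{2j}$ in $w_j$. It has degree at most $3$, and its difference in the directions $s,t,w_i$ gives
$$p^{2j}\bigl(z_{stij}-R_{sti}\zeta_j-\alpha_{st}\beta_{ij}-\alpha_{si}\beta_{tj}-\alpha_{ti}\beta_{sj}\bigr)\in\ZZ.$$
By the second hypothesis $\alpha_{si},\alpha_{ti},\beta_{sj},\beta_{tj}$ are integers. Hence
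$$p^{2j}(\gamma_{ij}-R_{sti}\zeta_j)\in\ZZ,\qquad\text{where }\gamma_{ij}=z_{stij}-\alpha_{st}\beta_{ij}\text{ is symmetric in }i,j.$$
Write $r_i=R_{sti}$. By periodicity $p^{2i}r_i\in\ZZ$. Comparing the index pairs $(i,i+1)$ and $(i+1,i)$ we obtain
\begin{equation}\label{chain}
p^{2i+2}(r_i\zeta_{i+1}-r_{i+1}\zeta_i)\in\ZZ\qquad(1\leq i<\ell).
\end{equation}
Since $p^{2i}r_i$ and $p^{2i}\zeta_i$ are integers, this condition depends only on the classes of the $r_i$ and $\zeta_i$ modulo $1$. As $\zeta_i\equiv p^{-i-1}$, it says that $p^ir_i\equiv p^{i+1}r_{i+1}\pmod1$.

The same calculation for the second Heisenberg component gives (\ref{chain}) with $\zeta'$ in place of $\zeta$. For $i=\ell-1$ we have $\zeta'_\ell\equiv p^{-\ell-1}$ and $\zeta'_{\ell-1}\equiv0$, so $p^{\ell-1}r_{\ell-1}\equiv0$. Following the chain back to its beginning we get $pr_1\equiv0\pmod1$.

On the other hand $pR=Q\lambda/p+p^2P$ in $\TT$. The coordinate $P$ has period $p^2$ in $w_1$, so $p^2P_{st1}=0$. Also $\lambda_s=\lambda_t=0$ and $\lambda_1=1$, so $(Q\lambda)_{st1}=Q_{st}$. Thus $pr_1\equiv Q_{st}/p\pmod1$, and the lemma follows.
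\end{proof}

Fix a metric $d$ on $\sX$ of diameter at most $1$. For two maps into $\sX$ from a probability space let $d_1$ denote their mean distance.

\begin{proposition}\label{nofactor} There is $\kappa>0$ with the following property. Let $N/\Gamma$ be a filtered nilmanifold and let $\pi:N/\Gamma\to\sX$ be a continuous nilspace morphism. Then for all sufficiently large $n$ there is no polynomial map $g:A_n\to N/\Gamma$ with $d_1(\pi\circ g,\phi_n)\leq4\kappa$.
\end{proposition}

\begin{proof} Choose $\kappa$ so small that two maps into $\sX$ at mean distance at most $4\kappa$ have the following two properties. First, their functions $\ee(\zeta)$, $\ee(\zeta')$, $\ee(\lambda/p^2)$ are at $L^2$ distance less than $1$. Second, their coordinates $Q$ agree with probability more than $7/8$.

Suppose that $g$ exists. By orthogonality of characters, the coordinates $\zeta,\zeta',\lambda$ of $\pi\circ g$ and of $\phi_n$ have the same linear parts. Their coordinates $Q$ are equal. Indeed, both are quadratic, and every point is a vertex of a $3$-cube on whose other seven vertices they agree.

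Let $a\in N_2$. The map $(s,t)\mapsto a^{st}$ is polynomial, so
$$\psi(w,s,t)=\pi\bigl(a^{st}g(0,0,w)\bigr)$$
is a nilspace morphism. It satisfies the hypotheses of Lemma \ref{stuck}. Write $q:N/\Gamma\to\ZZ_p$ for $Q\circ\pi$ modulo $p$, and put $o=g(0)$. The lemma says that $q(ao)=q(o)$. For any $b\in N$ the map $(r,s,t)\mapsto a^{st}b^ro$ is a cube on $\{0,1\}^3$, and the alternating sum of $q$ over it vanishes. This gives $q(abo)-q(bo)=q(ao)-q(o)=0$.

Thus $q$ is invariant under $N_2$, and $\ee(q/p)$ is a continuous function on the compact abelian group $N/N_2\Gamma$. Approximate it uniformly within $1/2$ by a trigonometric polynomial, chosen independently of $n$. The projection of $g$ to $N/N_2\Gamma$ is affine. Therefore
$$\ee(q\circ g/p)=\ee\Bigl(\sum_{j\in J}x_jy_j/p\Bigr)$$
has a Fourier coefficient whose modulus is bounded below independently of $n$. But all its Fourier coefficients have modulus at most $p^{-n}$. So $n$ is bounded.
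\end{proof}

\subsection{Proof that nilspaces are necessary}

We use the stability theorem of Candela and Szegedy \cite[Theorem 4.2]{CS}, which for our $4$-step nilspace $\sX$ reads as follows.

\begin{quote}\it For every $\kappa>0$ there is $\delta>0$ with the following property. Let $\pi_0$ be a Borel map from any compact nilspace to $\sX$. Suppose that, for a set of $5$-cubes of Haar measure at least $1-\delta$, the image under $\pi_0$ is within $\delta$ of some cube of $\sX$ at every vertex. Then there is a continuous nilspace morphism $\pi$ with $d_1(\pi,\pi_0)\leq\kappa$.
\end{quote}

\begin{proof}[Proof of Theorem \ref{negative}] Take $\kappa$ from Proposition \ref{nofactor} and a corresponding $\delta\leq\kappa$. Pass to a subsequence along which the distributions of $\phi_n$ converge to a measure $\nu$ on $\sX$. Choose nonempty open sets $O_1,\dots,O_K\subseteq\sX$ with disjoint closures, with diameters at most $\delta$, and with $\nu(\bigcup_jO_j)\geq1-\delta/64$. Choose a continuous $F_0:\sX\to[0,1]$ that equals $j/K$ on $O_j$. Put
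$$f_n=F_0\circ\phi_n,\qquad\epsilon=\frac{\delta}{64\cdot18K^2}.$$

Suppose that $f_n=F\circ g_n+e_n+r_n$ along a subsequence, as in the statement. The function $h_n=f_n-F\circ g_n$ is a fixed continuous function composed with a nilspace morphism into the $k$-step nilspace $\sX\times N/\Gamma$. In this nilspace one vertex of a $(k+1)$-cube is a continuous function of the others. By the Stone--Weierstrass theorem, the value of $h_n$ at that vertex can be approximated uniformly by a bounded number of products of bounded functions of the other vertices, with bounds independent of $n$. Since $\|r_n\|_1$ is bounded, the Gowers--Cauchy--Schwarz inequality gives $\langle h_n,r_n\rangle\to0$. Hence
$$\|h_n\|_2^2=\langle h_n,e_n+r_n\rangle\leq2\epsilon+o(1).$$

Let $C_j\subseteq N/\Gamma$ be the set where $|F-j/K|\leq1/(3K)$. These sets are closed and disjoint. Call $x\in A_n$ {\bf good} if $\phi_n(x)\in O_j$ and $g_n(x)\in C_j$ for some $j$. By Chebyshev's inequality the proportion of points that are not good is at most
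$$\delta/64+18K^2\epsilon+o(1)=\delta/32+o(1).$$
Define $\pi_0:N/\Gamma\to\sX$ to be a fixed point of $O_j$ on $C_j$, and to be constant outside $\bigcup_jC_j$. Then $d(\pi_0(g_n(x)),\phi_n(x))\leq\delta$ for good $x$.

Consider the $5$-cubes of $N/\Gamma$ whose vertices lie in $\bigcup_jC_j$ and whose image under $\pi_0$ is within $\delta$ of a cube of $\sX$ at every vertex. They form a closed set. It contains the image under $g_n$ of every cube with $32$ good vertices. By equidistribution its Haar measure is at least $1-\delta$. The stability theorem gives a continuous nilspace morphism $\pi:N/\Gamma\to\sX$ with $d_1(\pi,\pi_0)\leq\kappa$.

The function that equals $d(\pi,\pi_0)$ on $\bigcup_jC_j$ and $0$ elsewhere is upper semicontinuous. So its average along $g_n$ is at most $\kappa+o(1)$. Consequently
$$d_1(\pi\circ g_n,\phi_n)\leq\kappa+\delta+\delta/32+o(1)\leq4\kappa$$
for all large $n$ in the subsequence. This contradicts Proposition \ref{nofactor}.
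\end{proof}

\end{document}
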